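\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\tensor}{\otimes}
\newcommand{\Ltensor}{\otimes^{\mathbf{L}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Pos}{\mathscr{P}}
\newcommand{\MM}{\mathscr{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Non-formality of configuration spaces]{Non-formality of configuration spaces\\ in positive characteristic}
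\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$ and every prime $p$, we show that the space of configurations of $k$ ordered points in $\RR^n$ is not formal in characteristic $p$ when $k$ is large. In the plane, formality fails exactly when $k\geq 4$. For $n\geq 3$ both formality and coformality fail when $k\geq 2(n-1)(p-1)+5$, and this bound has the right order of magnitude in $n$ and $p$. It follows that the configuration spaces of $\RR^n$ are all formal over a commutative ring if and only if the ring is a $\QQ$-algebra.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about what happens to the formality of Euclidean configuration spaces when rational coefficients are replaced by finite ones. The space $F(\RR^n,k)$ of $k$ distinct ordered points in $\RR^n$ is rationally formal, by theorems of Arnold and Kontsevich \cite{Arnold,Kontsevich,LV}, and its cohomology algebra is Koszul. It is therefore one of the main examples in Berglund's theory of \emph{Koszul spaces}, the spaces that are at once formal and coformal \cite{Berglund}. Berglund asks how far his description of loop space homology by Koszul duality extends to finite coefficients. A prior question is whether the spaces concerned remain formal and coformal.

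For configuration spaces the homological evidence is all in favour. The cohomology and, for $n\geq 3$, the loop space homology are torsion free. Over every field they are Koszul algebras, dual to each other. Our main result is that formality nevertheless fails, in every dimension and at every prime.

In positive characteristic cochains do not in general have commutative models, so the relevant notions are the associative ones. Let $R$ be a commutative ring.
\begin{itemize}
\item A space $X$ is \emph{formal over $R$} if $C^*(X;R)$ is joined to its cohomology by a zig-zag of quasi-isomorphisms of associative differential graded $R$-algebras.
\item A simply connected space $X$ is \emph{coformal over $R$} if $C_*(\Omega X;R)$ is joined to its homology in the same way.
\end{itemize}
For simply connected spaces of finite type and $R=\QQ$ these are the usual notions \cite{Saleh}. No compatibility with permutations of the points, or with operad structures, is required.

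\begin{theorem} \label{thm:main}
Let $n\geq 3$ and let $\FF$ be a field of characteristic $p>0$. If
$$k\geq 2(n-1)(p-1)+5,$$
then $F(\RR^n,k)$ is neither formal nor coformal over $\FF$.
\end{theorem}

The proof occupies Sections \ref{sec:depth} and \ref{sec:conf}. Its algebraic core is Theorem \ref{thm:rigid}, a vanishing theorem valid in all characteristics. It implies that the boundary faces of the compactified configuration space, viewed as modules over the loop space homology, admit no deformations in a range that grows with the number of points. If the whole space were coformal, a suitable diagram of faces would therefore be formal in a range as well. This is excluded by a Borsuk--Ulam argument: the diagram encodes a cyclic permutation of $p$ clusters of points, even though no symmetry was assumed.

In the plane we find the exact answer, and it does not depend on the prime. It is proved in Section \ref{sec:plane}.

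\begin{theorem} \label{thm:plane}
Let $\FF$ be a field of positive characteristic. Then $F(\RR^2,k)$ is formal over $\FF$ if and only if $k\leq 3$.
\end{theorem}

For $n\geq 3$, on the other hand, the number of points must grow with both $n$ and $p$. The next result is a routine consequence of work of Boavida de Brito and Horel \cite{BH}. We include it, with a proof at the end of Section \ref{sec:conf}, to show how close Theorem \ref{thm:main} is to being optimal.

\begin{theorem} \label{thm:range}
Let $n\geq 3$ and let $\FF$ be a field of characteristic $p>0$. If $k\leq (n-2)(p-1)+2$, then $F(\RR^n,k)$ is formal and coformal over $\FF$.
\end{theorem}

Here are two consequences. The first identifies the coefficient rings for which the theorems of Arnold and Kontsevich hold.

\begin{corollary} \label{cor:rings}
Let $n\geq 2$ and let $R$ be a commutative ring. The spaces $F(\RR^n,k)$ are formal over $R$ for all $k$ if and only if $R$ is a $\QQ$-algebra.
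\end{corollary}

\begin{proof}
These spaces are homotopy equivalent to finite complexes and have free cohomology, so formality is preserved by derived extension of scalars along any ring homomorphism. It thus passes from $\QQ$ to every $\QQ$-algebra. If a prime $p$ is not invertible in $R$, then $R$ maps to a field of characteristic $p$, and Theorem \ref{thm:main} or Theorem \ref{thm:plane} applies.
\end{proof}

The second concerns finite type invariants of braids. A \emph{multiplicative expansion} of the pure braid group $P_k$ over $R$ is a homomorphism $Z$ from $P_k$ to the units of the completed $R$-algebra of horizontal chord diagrams, such that $Z(g)=1+[g]+\cdots$, where $[g]$ is the homology class of $g$. The Kontsevich integral is an example in characteristic zero.

\begin{corollary} \label{cor:expansion}
If $k\geq 4$ and $P_k$ has a multiplicative expansion over $R$, then $R$ is a $\QQ$-algebra.
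\end{corollary}

\begin{proof}
Otherwise we may assume that $R$ is a field of positive characteristic. Restrict $Z$ to the second factor of $P_4\cong \ZZ\times \pi_1(M_{0,5})$. Then set to zero the chords that meet a strand other than the first four, as well as the sum of the six remaining chords. The result contradicts Proposition \ref{prop:expansion}.
\end{proof}

The closest earlier work is that of Salvatore \cite{Salvatore}. He proved Theorem \ref{thm:plane} in characteristic $2$ by computing an explicit Hochschild cocycle in a simplicial model, and he showed that $F(\RR^n,k)$ is formal over every ring if $k\leq n$. Partial formality results modulo $p$ were obtained by Cirici and Horel \cite{CH} and by Boavida de Brito and Horel \cite{BH}. Matei \cite{Matei} found non-zero Massey products modulo odd primes for other hyperplane arrangements. To our knowledge, no space $F(\RR^n,k)$ was known to be non-formal for $n\geq 3$ or at an odd prime.

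Two ideas in the proofs come from elsewhere. It is well known that the chains of $F(\RR^n,p)$ are not formal modulo $p$ \emph{equivariantly}, because the symmetric group acts freely. We use this in the form familiar from the topological Tverberg theorem \cite{BSS,Dold}. Also, the principle that the boundary of a configuration space can be recognized from centralizers in its fundamental group appears in the work of Ivanov \cite{Ivanov} and Nakamura \cite{Nakamura}. Theorem \ref{thm:rigid} and Lemma \ref{lem:centralizer} are cohomological versions of this principle for associative algebras.

For $n\geq 3$ we do not decide the cases that lie between the bounds of Theorems \ref{thm:main} and \ref{thm:range}.

\section{Rigidity for infinitesimal braid algebras} \label{sec:depth}
In this section $\FF$ is any field and $n\geq 3$. Commutators and tensor products follow the Koszul sign rule. The goal is Theorem \ref{thm:rigid}.

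\subsection{Depth of modules over Hopf algebras}
Hopf algebras will be graded, connected, cocommutative and of finite type. Such an algebra is free, as a left and as a right module, over any Hopf subalgebra \cite[Theorem 4.4]{MM}. Modules are graded and bounded below. We write $\HH^i(B;W)=\Ext^i_B(\FF,W)$.

A \emph{free extension} is a split surjection of Hopf algebras $B\rightarrow B'$ whose Hopf kernel $T$ is a tensor algebra on finitely many primitive elements. We call $B$ \emph{admissible} if it is obtained from $\FF$ by finitely many free extensions. In that case $\FF$ has a finite resolution by finitely generated free $B$-modules.

\begin{definition}
The \emph{depth} of a $B$-module $W$, written $\depth_B W$, is the least $i$ for which $\HH^i(B;W)\neq 0$, or $\infty$ if there is no such $i$.
\end{definition}

\begin{lemma} \label{lem:depth}
Assume that all Hopf algebras below are admissible, and let $W$ be a $B$-module.
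\begin{enumerate}
\item The class of modules of depth at least $r$ is closed under shifts, direct sums, direct summands and extensions. It contains $W$ if $W$ has a descending filtration, finite in each degree, whose successive quotients are in the class. \label{d1}
\item $\depth_B (W'\tensor W)\geq \depth_B W$ for every $B$-module $W'$. \label{d2}
\item If $B=B_1\tensor B_2$, then $\depth_B W\geq \depth_{B_1}W$. \label{d3}
\item If $B\rightarrow B'$ is a free extension with kernel $T$ and $\HH^0(T;W)=0$, then \label{d4}
$$\depth_B W=1+\depth_{B'}\HH^1(T;W).$$
\item If $B\rightarrow B'$ is a free extension with kernel $T$ and $W'$ is a $B'$-module, then $\depth_B(W\tensor W')\geq \depth_{B'}W'$. If moreover $\HH^0(T;W)=0$, then $\depth_B(W\tensor W')\geq 1+\depth_{B'}W'$. \label{d5}
\end{enumerate}
\end{lemma}

\begin{proof}
Compute $\HH^*(B;W)$ with a finite resolution of $\FF$ by finitely generated free modules. In a given internal degree the resulting complex involves only finitely many degrees of $W$. So \eqref{d1} follows from the long exact sequence. For \eqref{d2}, filter $W'$ by the submodules $W'_{\geq j}$, whose successive quotients are trivial modules.

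Parts \eqref{d3} and \eqref{d4} follow from the Hochschild--Serre spectral sequences for $B_1\subseteq B$ and $T\subseteq B$, since $\HH^j(T;-)=0$ for $j\geq 2$. In \eqref{d5} the algebra $T$ acts trivially on $W'$, so there is an isomorphism of $B'$-modules $\HH^j(T;W\tensor W')\cong \HH^j(T;W)\tensor W'$. Now apply \eqref{d2} to the rows of the spectral sequence.
\end{proof}

\subsection{Forgetting and cabling}
For a finite set $S$, let $F[S]$ be the Fulton--MacPherson compactification of the space of injections $S\rightarrow \RR^n$ modulo translations and dilations. We use the following facts, for which see \cite[Chapter 5]{LV}. The space $F[S]$ is homotopy equivalent to $F(\RR^n,|S|)$, equivariantly with respect to permutations. For $S'\subseteq S$ the forgetful map $F[S]\rightarrow F[S']$ is a fibre bundle. A surjection $q\colon S\rightarrow V$ determines an operad composition map
\begin{equation} \label{eq:face}
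F[V]\times \prod_{v\in V}F[q^{-1}(v)]\longrightarrow F[S].
\end{equation}
This map is an embedding and is compatible with forgetful maps. Its image $Y_q$ is the face on which each fibre of $q$ forms an infinitesimal cluster.

Put $U(S)=\HH_*(\Omega F[S];\FF)$. By \cite{CG,FH}, this Hopf algebra has primitive generators $t_{ab}=(-1)^n t_{ba}$ of degree $n-2$, for distinct $a,b\in S$, and defining relations
$$[t_{ab},t_{cd}]=0,\qquad [t_{ab},t_{ca}+t_{cb}]=0\qquad (\text{$a,b,c,d$ distinct}).$$
Moreover, the forgetful map $U(S)\rightarrow U(S\setminus c)$ is a free extension whose kernel is the tensor algebra on the elements $t_{ca}$. In particular $U(S)$ is admissible.

The map \eqref{eq:face} induces a homomorphism
$$B_q:=U(V)\tensor\bigotimes_{v\in V}U(q^{-1}(v))\longrightarrow U(S).$$
On $U(q^{-1}(v))$ it is given by $t_{ab}\mapsto t_{ab}$. On $U(V)$ it is the \emph{cabling map}
$$t_{uv}\longmapsto \sum_{q(a)=u,\ q(b)=v}t_{ab}.$$
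Forgetting to a set of representatives of the fibres, and to the fibres themselves, gives a left inverse. We may therefore regard $B_q$ as a Hopf subalgebra of $U(S)$. Let
$$M_q=U(S)\tensor_{B_q}\FF,$$
and let $M_q^+$ be its part of positive degree. As a $B_q$-module, $M_q=\FF\oplus M_q^+$.

\begin{theorem} \label{thm:rigid}
For every surjection of finite sets $q\colon S\rightarrow V$,
$$\depth_{B_q}M_q^+\geq \depth_{U(V)}M_q^+\geq |V|-2.$$
\end{theorem}

The proof is by induction on $|S|$. We first study the effect of adding a single point.

\subsection{One additional point}
Let $c\notin V$ and put $G=U(V\cup c)$. The kernel $T_0$ of $G\rightarrow U(V)$ is the tensor algebra on the elements $y_v=t_{cv}$. For $i\in V$, let $\delta_i\colon U(V)\rightarrow G$ be the cabling map of the retraction $V\cup c\rightarrow V$ that sends $c$ to $i$. Also put $y_\infty=\sum_{v\in V} y_v$ and define $\delta_\infty$ by $t_{uv}\mapsto t_{uv}$. For every $v\in V\cup\infty$, the map $\delta_v$ is a section of $G\rightarrow U(V)$ and its image commutes with $y_v$.

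For $i,j\in V$, let $T_0^{ij}$ denote $T_0$ with the $U(V)$-module structure in which a generator $t$ acts by
\begin{equation} \label{eq:twist}
t\cdot w=\delta_i(t)\,w-(-1)^{|t||w|}\,w\,\delta_j(t).
\end{equation}
The right hand side lies in $T_0$ because $T_0$ is normal in $G$ and $\delta_i(t)-\delta_j(t)\in T_0$. Define quotient modules
$$N^{ij}=T_0^{ij}/T_0y_j\quad (i\neq j),\qquad N^{ii}=T_0^{ii}/(T_0y_i+\FF).$$

\begin{proposition} \label{prop:point}
We have $\depth_{U(V)}N^{ij}\geq |V|-2$ for all $i,j\in V$.
\end{proposition}

\begin{proof}
Fix $i$ and consider the $G$-module $M=G\tensor_{\delta_iU(V)}\FF$. It is free of rank one over $T_0$, and its restriction along $\delta_j$ is $T_0^{ji}$. We will show that $M$ has large depth and that each $N^{ij}$ is a summand of $\HH^1(T_0;M)$.

For $b\in V\setminus i$, let
$$P_b=U(\{i,b,c\})\tensor_{\delta_iU(\{i,b\})}\FF,$$
viewed as a $G$-module through the forgetful map, and let $P=\bigotimes_b P_b$. The kernel of the free extension $G\rightarrow U((V\setminus b)\cup c)$ acts trivially on $P_{b'}$ for $b'\neq b$. It has no invariants in $P_b$, because it contains $t_{cb}$ and $P_b$ is free over the tensor algebra on $t_{ci}$ and $t_{cb}$. Removing the points $b$ one at a time and using Lemma \ref{lem:depth}\eqref{d5}, we get $\depth_G P\geq |V|-1$.

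The element $1\tensor\cdots\tensor 1$ of $M\tensor P$ is invariant under $\delta_iU(V)$. It therefore defines a $G$-linear map $M\rightarrow M\tensor P$, and this is a section of the map induced by the augmentation $P\rightarrow \FF$. By Lemma \ref{lem:depth}\eqref{d1} and \eqref{d2} we have $\depth_G M\geq |V|-1$. Since $\HH^0(T_0;M)=0$, Lemma \ref{lem:depth}\eqref{d4} gives
\begin{equation} \label{eq:h1}
\depth_{U(V)}\HH^1(T_0;M)\geq |V|-2.
\end{equation}

Up to a shift, $\HH^1(T_0;M)$ is the space of families $(w_v)_{v\in V}$ of elements of $M$, modulo the families $(y_vw)_{v\in V}$ with $w\in M$. For $v\in V\cup\infty$, restriction to the tensor algebra $\FF[y_v]$ is a map
$$r_v\colon \HH^1(T_0;M)\longrightarrow \HH^1(\FF[y_v];M)=M/y_vM.$$
It sends a family to $w_v$ if $v\in V$, and to $\sum_{u} w_u$ if $v=\infty$. The section $\delta_v$ defines a map of extensions from $\FF[y_v]\tensor U(V)\rightarrow U(V)$ to $G\rightarrow U(V)$. So $r_v$ is $U(V)$-linear when $U(V)$ acts on the target through $\delta_v$. Write $\epsilon\colon M\rightarrow\FF$ for the augmentation. We claim that
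$$0\longrightarrow \HH^1(T_0;M)\stackrel{r}{\longrightarrow}\bigoplus_{v\in V\cup\infty}M/y_vM\longrightarrow \FF\longrightarrow 0$$
is exact, where the last map is $\epsilon(w_\infty)-\sum_{v\in V}\epsilon(w_v)$.

Suppose that $w_v=y_vu_v$ for all $v\in V$ and that $\sum_v w_v=y_\infty u$. Since $M$ is free, $u_v=u$ for all $v$. Thus $r$ is injective. Next suppose that $\epsilon(w_\infty)=\sum_{v\in V}\epsilon(w_v)$. Then $w_\infty-\sum_v w_v=\sum_v y_vu_v$ for some elements $u_v$, and the family $(w_v+y_vu_v)_{v\in V}$ has the prescribed restrictions. This proves the claim.

The class of $1$ in $M/y_iM$ is invariant and has non-zero image in $\FF$. Dividing by it, we obtain an isomorphism of $U(V)$-modules
$$\HH^1(T_0;M)\cong M/(y_iM+\FF)\ \oplus \bigoplus_{v\in (V\setminus i)\cup\infty}M/y_vM.$$
For $j\in V$ we have $M/y_jM=T_0^{ji}/y_jT_0$, and the antipode of $T_0$ identifies this module with $T_0^{ij}/T_0y_j$. Hence every $N^{ij}$ is a summand of $\HH^1(T_0;M)$, and \eqref{eq:h1} finishes the proof.
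\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The first inequality is Lemma \ref{lem:depth}\eqref{d3}. We prove the second by induction on $|S|$. If $q$ is a bijection then $M_q^+=0$. Otherwise choose $c\in S$ such that the restriction $q'$ of $q$ to $S'=S\setminus c$ is still surjective, and put $j=q(c)$.

The kernel $T$ of $U(S)\rightarrow U(S')$ is the tensor algebra on the elements $x_e=t_{ce}$, for $e\in S'$. The restriction $B_q\rightarrow B_{q'}$ is a free extension, and its kernel $T_1$ is generated by the $x_e$ with $q(e)=j$. Let $L=T\cdot B_q\subseteq U(S)$. This is a free extension of $B_{q'}$ with kernel $T$, so
$$U(S)\tensor_L\FF\cong M_{q'},\qquad W:=L\tensor_{B_q}\FF\cong T\tensor_{T_1}\FF.$$
The $L$-bimodule $U(S)/L$ is free as a right module, and $M_q=U(S)\tensor_LW$. We get an exact sequence of $U(V)$-modules
\begin{equation} \label{eq:step}
0\longrightarrow W/\FF\longrightarrow M_q/\FF\longrightarrow (U(S)/L)\tensor_LW\longrightarrow 0.
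\end{equation}
The filtration of $W$ by degree induces a filtration of the third term. Its successive quotients are sums of shifts of $(U(S)/L)\tensor_L\FF\cong M_{q'}^+$. By induction, the third term has depth at least $|V|-2$. It remains to prove the same for $W/\FF$.

Embed $G=U(V\cup c)$ in $U(S)$ by the cabling map of $q'\cup \operatorname{id}_c$. Then $y_v=\sum_{q'(e)=v}x_e$. The composite $\delta_i\colon U(V)\rightarrow G\subseteq U(S)$ is the cabling map of the extension of $q'$ that sends $c$ to $i$. In particular its image commutes with $x_e$ whenever $q(e)=i$, and $\delta_j$ is the given embedding of $U(V)$ in $B_q$. Formula \eqref{eq:twist} also defines module structures $T^{ii'}$ on $T$, and as a $U(V)$-module $W$ is a quotient of $T^{jj}$.

Choose one element in each fibre of $q'$, and let $E\subseteq S'$ be the set of the remaining elements. Then $T$ is freely generated by the $y_v$ and the $x_e$ with $e\in E$. Cutting each word at its last letter of the form $x_e$ gives
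$$T=T_0\oplus\bigoplus_{e\in E}T\,x_e\,T_0.$$
If $q(e)=i$, then $x_e$ commutes with the image of $\delta_i$. The Leibniz rule then shows that $Tx_eT_0$ is a submodule of $T^{jj}$, isomorphic to a shift of $T^{ji}\tensor T_0^{ij}$. Now $W$ is the quotient of $T$ by the words ending in $y_j$ and the words ending in some $x_e$ with $e\in E$ and $q(e)=j$. Therefore, up to shifts,
$$W/\FF\cong N^{jj}\oplus\bigoplus_{e\in E}T^{j,q(e)}\tensor N^{q(e),j}.$$
This has depth at least $|V|-2$ by Proposition \ref{prop:point} and Lemma \ref{lem:depth}\eqref{d2}. By \eqref{eq:step}, so does $M_q/\FF\cong M_q^+$.
\end{proof}

\section{Formality and clusters of points} \label{sec:conf}
We continue to assume that $n\geq 3$. The algebra $H=\HH^*(F(\RR^n,k);\FF)$ is generated in degree $n-1$. We say that classes of degree $(n-1)w$ have \emph{weight} $w$; the largest weight that occurs is $k-1$. The Arnold relations give $H$ a PBW-basis over any field, so $H$ is Koszul \cite{Priddy}. We use minimal $A_\infty$-models of algebras and modules as in \cite{Keller}.

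\subsection{Diagrams of modules over a formal algebra}
The first observation is standard.

\begin{lemma} \label{lem:coformal}
If $F(\RR^n,k)$ is formal over $\FF$, then it is coformal over $\FF$.
\end{lemma}

\begin{proof}
Augmentations cause no difficulty, because the part of positive degree of a minimal model is an ideal and is preserved by $A_\infty$-morphisms. By Adams' theorem \cite{Adams}, the chain algebra of the loop space is quasi-isomorphic to the dual of the bar construction on the cochains. By formality we may replace the cochains by $H$. As $H$ is Koszul, the dual of its bar construction maps quasi-isomorphically onto the quadratic dual of $H$, which has zero differential.
\end{proof}

Let $U$ be a connected graded algebra with zero differential and let $\Pos$ be a finite poset. By a \emph{diagram} we mean a functor defined on $\Pos^{op}$. Diagrams of chain complexes are the same as differential graded modules over the incidence algebra $\FF\Pos^{op}$, and we work in their derived category. Let $\tau_{\leq d}$ denote the truncation that kills the homology above degree $d$.

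\begin{proposition} \label{prop:section}
Let $\MM$ be a diagram of differential graded $U$-modules, with homology $M$. Suppose that $M$ vanishes in negative degrees and is the constant diagram $\FF$ in degree $0$. Let $M^+$ be its part of positive degree, and suppose that
$$\Ext^i_U(M_{\sigma'},M_\sigma^+)=0\qquad\text{for all $\sigma\leq\sigma'$ and all $i\leq d+1$.}$$
Then the map from $\tau_{\leq d}(\FF\Ltensor_U\MM)$ to its zeroth homology $\FF$ has a section in the derived category of diagrams.
\end{proposition}

\begin{proof}
Regard $\MM$ as a differential graded module over $\Lambda=U\tensor\FF\Pos^{op}$. The bar resolution in the direction of $\Pos$ gives a spectral sequence
$$E_1^{r,i}=\prod_{\sigma_0<\cdots<\sigma_r}\Ext^i_U(M_{\sigma_r},M^+_{\sigma_0})\ \Longrightarrow\ \Ext_\Lambda^{r+i}(M,M^+).$$
Thus $\Ext^i_\Lambda(M,M^+)=0$ for $i\leq d+1$.

Choose a minimal $A_\infty$-model for $\MM$. It has operations $m_j\colon\Lambda^{\tensor (j-1)}\tensor M\rightarrow M$ which raise degree by $j-2$, and $m_2$ is the action on homology. For $j\geq 3$ the operation $m_j$ takes values in $M^+$. If $m_3,\ldots,m_{j-1}$ vanish, then $m_j$ is a cocycle in the bar complex and represents a class in $\Ext_\Lambda^{j-1}(M,M^+)$. For $j\leq d+2$ it is therefore the coboundary of a cochain $f$. Transporting the structure along the $A_\infty$-isomorphism with components $\operatorname{id}$ and $\pm f$ removes $m_j$ and leaves the lower operations unchanged. So we may assume that $m_j=0$ for $3\leq j\leq d+2$.

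The remaining higher operations raise degree by at least $d+1$, so they vanish on $M/M_{>d}$. Hence there are maps
$$\MM\longrightarrow M/M_{>d}\longleftarrow M$$
in the derived category of $\Lambda$, where the last two terms are ordinary graded modules. The fibres of both maps have homology only in degrees above $d$, and the functor $\FF\Ltensor_U-$ preserves this property. It follows that
$$\tau_{\leq d}(\FF\Ltensor_U\MM)\simeq\tau_{\leq d}(\FF\Ltensor_UM).$$
Since $U$ and $M$ have zero differentials, the normalized bar construction $B(\FF,U,M)$ is the direct sum, as a diagram, of its components of fixed internal degree. The component of internal degree $0$ is the constant diagram $\FF$. Its inclusion gives the section.
\end{proof}

\subsection{A diagram of clusters}
Now let $\FF$ have characteristic $p>0$ and put $d=(n-1)(p-1)$. Let $K$ be a set with $k\geq 2d+5$ elements. Write $K=A\sqcup Z$, where
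$$|A|=d+p+1,\qquad |Z|\geq d+4-p.$$
The points of $A$ will be grouped into clusters. The points of $Z$ serve to make Theorem \ref{thm:rigid} effective.

Let $\widetilde\Pos$ be the poset of $p$-tuples $(I_1,\ldots,I_p)$ of pairwise disjoint non-empty subsets of $A$, ordered by inclusion in each coordinate. The cyclic group $C_p$ acts freely on it by permuting the coordinates. If $\sigma\leq\sigma'$ and $\sigma\leq g\sigma'$, then $g=1$. So $\Pos=\widetilde\Pos/C_p$ is a poset, and $|\widetilde\Pos|\rightarrow|\Pos|$ is a regular covering with group $C_p$.

For $\sigma\in\Pos$, write $[\sigma]$ for the $p$-element set $\{I_1,\ldots,I_p\}$. A relation $\sigma\leq\sigma'$ identifies $[\sigma]$ with $[\sigma']$. Thus $\Phi_\sigma=F[[\sigma]]$ defines a diagram of spaces $\Phi$ in which all maps are homeomorphisms.

\begin{proposition} \label{prop:tverberg}
The augmentation $C_*(\Phi;\FF)\rightarrow\FF$ has no section in the derived category of diagrams.
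\end{proposition}

\begin{proof}
The homotopy colimit of $\Phi$ is the bundle
$$\mathscr{E}=|\widetilde\Pos|\times_{C_p}F[\{1,\ldots,p\}]$$
over $|\Pos|$. A section would induce a section on homotopy colimits, so the map $\HH^*(|\Pos|;\FF)\rightarrow\HH^*(\mathscr{E};\FF)$ would be injective.

The poset $\widetilde\Pos$ is the face poset of the $p$-fold deleted product of a simplex of dimension $d+p$. This complex is $d$-connected \cite[Lemma 1]{BSS}. Hence a non-zero class in $\HH^{d+1}(BC_p;\FF)$ has non-zero image in $\HH^{d+1}(|\Pos|;\FF)$. On the other hand, the composite $\mathscr{E}\rightarrow|\Pos|\rightarrow BC_p$ factors up to homotopy through $F(\RR^n,p)/C_p$. The latter space has no cohomology above degree $d$, because $F(\RR^n,p)$ has an equivariant deformation retraction onto a free cell complex of dimension $d$ \cite{BZ}. So the class maps to zero in the cohomology of $\mathscr{E}$.
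\end{proof}

For $\sigma\in\Pos$ put
$$S_\sigma=I_1\cup\cdots\cup I_p\cup Z,\qquad V_\sigma=[\sigma]\sqcup Z,$$
and let $q_\sigma\colon S_\sigma\rightarrow V_\sigma$ be the map that collapses each $I_j$ to a point. Note that $|V_\sigma|\geq d+4$. We abbreviate $Y_{q_\sigma}$, $B_{q_\sigma}$ and $M_{q_\sigma}$ to $Y_\sigma$, $B_\sigma$ and $M_\sigma$. Let $X_\sigma\subseteq F[K]$ be the preimage of the face $Y_\sigma$ under the forgetful map $F[K]\rightarrow F[S_\sigma]$.

If $\sigma\leq\sigma'$, then forgetting points maps $Y_{\sigma'}$ to $Y_\sigma$, by a map that is the identity on the factor $F[V_\sigma]$. Hence $X_{\sigma'}\subseteq X_\sigma$, and the composites
\begin{equation} \label{eq:centres}
X_\sigma\longrightarrow Y_\sigma\longrightarrow F[V_\sigma]\longrightarrow \Phi_\sigma
\end{equation}
form a map of diagrams $X\rightarrow\Phi$. It records the positions of the $p$ clusters.

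Put $U=U(K)$, and regard $M_\sigma$ as a $U$-module through $U\rightarrow U(S_\sigma)$.

\begin{lemma} \label{lem:ext}
If $\sigma\leq\sigma'$, then $\Ext^i_U(M_{\sigma'},M^+_\sigma)=0$ for $i\leq d+1$.
\end{lemma}

\begin{proof}
Let $U'\subseteq U$ be the Hopf subalgebra obtained by pulling back the iterated free extension $U\rightarrow U(S_{\sigma'})$ to $B_{\sigma'}$. Then $M_{\sigma'}=U\tensor_{U'}\FF$, so the group in question is $\HH^i(U';M_\sigma^+)$. The algebra $U'$ acts on $M_\sigma^+$ through the forgetful maps $U'\rightarrow B_{\sigma'}\rightarrow B_\sigma$, and both are composites of free extensions. Lemma \ref{lem:depth}\eqref{d5}, with $W=\FF$, and Theorem \ref{thm:rigid} give
$$\depth_{U'}M^+_\sigma\geq\depth_{B_\sigma}M_\sigma^+\geq|V_\sigma|-2\geq d+2,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:coformal} it is enough to show that $F[K]$ is not coformal. Let $\mathscr{U}=C_*(\Omega F[K];\FF)$, formed with Moore loops. Let $\MM_\sigma$ be the chain complex of the space of Moore paths in $F[K]$ that start at the base point and end in $X_\sigma$. Then $\MM$ is a diagram of differential graded $\mathscr{U}$-modules, and there is an equivalence of diagrams
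$$\FF\Ltensor_{\mathscr{U}}\MM\simeq C_*(X;\FF).$$

Since $F[K]\rightarrow F[S_\sigma]$ is a fibration, the path space defining $\MM_\sigma$ is equivalent to the homotopy fibre of $Y_\sigma\rightarrow F[S_\sigma]$. This fibre is the homotopy orbit space of $\Omega Y_\sigma$ acting on $\Omega F[S_\sigma]$. As $U(S_\sigma)$ is free over $B_\sigma$, the bar spectral sequence collapses and gives an isomorphism of $U$-modules
$$\HH_*(\MM_\sigma)\cong U(S_\sigma)\tensor_{B_\sigma}\FF=M_\sigma.$$

Suppose that $\mathscr{U}$ is joined to $U$ by quasi-isomorphisms. We may assume that the zig-zag induces the identity on homology. Transport $\MM$ along it to a diagram of differential graded $U$-modules. This changes neither the homology modules nor the derived tensor product with $\FF$. By Lemma \ref{lem:ext} and Proposition \ref{prop:section}, the augmentation $\tau_{\leq d}C_*(X;\FF)\rightarrow\FF$ has a section.

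The spaces $\Phi_\sigma$ have no homology above degree $d$. So \eqref{eq:centres} induces a map
$$\tau_{\leq d}C_*(X;\FF)\longrightarrow\tau_{\leq d}C_*(\Phi;\FF)\simeq C_*(\Phi;\FF),$$
compatible with the augmentations. Composing it with the section contradicts Proposition \ref{prop:tverberg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
By extension of scalars and Lemma \ref{lem:coformal}, it suffices to prove formality over $\FF_p$. Consider a minimal $A_\infty$-model on $H$. For degree reasons $m_j$ vanishes unless $j=2+(n-1)s$ for some $s\geq 0$, and then it lowers weight by $s$.

Boavida de Brito and Horel \cite{BH} construct an action of the Grothendieck--Teichm\"uller group on the $p$-completed little $n$-discs operad, which on homology in degree $n-1$ is given by the cyclotomic character. This character is surjective. Hence, for a generator $\lambda$ of $\FF_p^\times$, the minimal model has an $A_\infty$-automorphism $\varphi$ whose linear part $\varphi_1$ is multiplication by $\lambda^w$ in weight $w$.

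The bar coalgebra is finite in each degree, and $\varphi^{p-1}$ acts unipotently on it. Replacing $\varphi$ by its prime-to-$p$ part, we may assume that $\varphi^{p-1}=1$. Let $\pi$ be the projection onto the cogenerators. The coalgebra automorphism determined by $\frac{1}{p-1}\sum_{i=1}^{p-1}\varphi_1^{-i}\pi\varphi^i$ conjugates $\varphi$ to $\varphi_1$. In the transported minimal model the operations commute with $\varphi_1$, so $m_j=0$ unless $p-1$ divides $s$.

Since $H$ is Koszul, its Hochschild cohomology in arity $j$ is a subquotient of $\Hom(\Tor_j^H(\FF_p,\FF_p),H)$, where $\Tor_j^H(\FF_p,\FF_p)$ has weight $j$. The component containing the obstruction $[m_j]$ takes values in weight $j-s=2+(n-2)s$. For $s\geq p-1$ this weight is at least $k$, so the component is zero. The higher operations can therefore be removed one after another.
\end{proof}

\section{Pure braid groups and configurations in the plane} \label{sec:plane}
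Let $\FF$ be a field of characteristic $p>0$. We first note that formality passes to retracts.

\begin{lemma} \label{lem:retract}
If $X$ is formal over $\FF$ and $Y$ is a homotopy retract of $X$, then $Y$ is formal over $\FF$.
\end{lemma}

\begin{proof}
Choose an $A_\infty$-morphism $C^*(X)\rightarrow\HH^*(X)$ inducing the identity on cohomology. The composite $C^*(Y)\rightarrow C^*(X)\rightarrow\HH^*(X)\rightarrow\HH^*(Y)$ is an $A_\infty$-quasi-isomorphism.
\end{proof}

We have $F(\RR^2,4)\simeq S^1\times M_{0,5}$, where $M_{0,5}$ is the moduli space of five ordered points on the Riemann sphere, the fifth being $\infty$. Put $\Gamma=\pi_1(M_{0,5})$. Let $t_{ij}\in \HH_1(M_{0,5};\ZZ)$ be the class of the Dehn twist along a curve that separates the points $i,j$ from the other three. The symmetric group $\Sigma_5$ permutes these classes transitively, and the lantern relation gives
\begin{equation} \label{eq:lantern}
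t_{45}=t_{12}+t_{13}+t_{23}.
\end{equation}

In this section $U$ denotes the tensor algebra on $\HH_1(M_{0,5};\FF)$ modulo the image of the reduced diagonal $\HH_2\rightarrow\HH_1\tensor\HH_1$. We grade it by word length, and commutators carry no signs. By Arnold's description of the cohomology \cite{Arnold}, $U$ is generated by the $t_{ij}$ with $i,j\leq4$, subject to the infinitesimal braid relations and the vanishing of the central element $\sum_{i<j\leq4}t_{ij}$. Put
$$x=t_{12},\quad y=t_{13},\quad a=t_{14},\quad b=t_{24},\quad c=t_{34},\quad t=t_{45}=-(a+b+c).$$
Then $U$ is the semidirect product of the free algebras $T=\FF\langle a,b,c\rangle$ and $\FF\langle x,y\rangle$, with
$$[x,a]=[a,b]=-[x,b],\quad [x,c]=0,\qquad [y,a]=[a,c]=-[y,c],\quad [y,b]=0.$$
In particular $t$ commutes with $x$ and $y$.

\begin{lemma} \label{lem:centralizer}
If $\xi\in U$ and both $[x,\xi]$ and $[y,\xi]$ lie in $[t,U]$, then $\xi\in\FF[t]+[t,U]$.
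\end{lemma}

\begin{proof}
We must find the common kernel of $\operatorname{ad}x$ and $\operatorname{ad}y$ on
$$U/[t,U]=(T/[t,T])\tensor\FF\langle x,y\rangle.$$
Given an element of this kernel, consider its component of highest degree in the second factor. The second tensor factors of this component commute with $x$ and $y$, so they are scalars. Hence the element lies in $T/[t,T]$.

Put $s=a+b$. Then $T=\FF\langle s,b,t\rangle$, and $\operatorname{ad}x$ is the derivation that kills $s$ and $t$ and sends $b$ to $bs-sb$. Fix a word $\ell_1\cdots\ell_m$ in $b$ and $t$. Identify the span of the words $s^{e_0}\ell_1s^{e_1}\cdots\ell_ms^{e_m}$ with the polynomial ring $\FF[s_0,\ldots,s_m]$. On this span, $\operatorname{ad}x$ is multiplication by $\sum_{\ell_i=b}(s_i-s_{i-1})$, which is non-zero if $b$ occurs. So the kernel of $\operatorname{ad}x$ on $T$ is $\FF\langle s,t\rangle=\FF\langle c,t\rangle$.

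The powers of $t$ and the words in $s,b,t$ that do not end in $t$ span a complement to $[t,T]$ in $T$, and this complement is stable under $\operatorname{ad}x$. Therefore the kernel of $\operatorname{ad}x$ on $T/[t,T]$ is the image of $\FF\langle c,t\rangle$. By symmetry, the kernel of $\operatorname{ad}y$ is the image of $\FF\langle b,t\rangle$. The grading of $T=\FF\langle b,c,t\rangle$ by the numbers of letters $b$ and $c$ descends to the quotient. So the two images intersect in the image of $\FF[t]$.
\end{proof}

\begin{proposition} \label{prop:expansion}
There is no homomorphism $Z\colon\Gamma\rightarrow(U/U_{\geq p+2})^\times$ such that $Z(g)\equiv1+[g]$ modulo $U_{\geq2}$ for all $g\in\Gamma$.
\end{proposition}

\begin{proof}
Suppose that $Z$ exists, and let $g$ be a Dehn twist of class $t$. We claim that $Z(g)$ is conjugate to a polynomial in $t$ modulo $U_{\geq p+1}$. Assume inductively that $2\leq m\leq p$ and that, after conjugating $Z$,
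$$Z(g)\equiv E(t)+\xi\pmod{U_{\geq m+1}},$$
where $E(t)=1+t+\cdots$ is a polynomial and $\xi\in U_m$.

The twist $g$ commutes with a twist $h$ of class $x$, because the two curves can be chosen disjoint. Write $Z(h)=1+h_1+h_2+\cdots$, with $h_1=x$. The components of degree at most $m$ of the equation $[Z(g),Z(h)]=0$ show successively that $h_1,\ldots,h_{m-1}$ commute with $t$. The component of degree $m+1\leq p+1$ then reads
$$[t,h_m]+[\xi,x]=0.$$
In the same way $[\xi,y]\in[t,U]$. By Lemma \ref{lem:centralizer} we have $\xi=\alpha t^m+[t,w]$, with $\alpha\in\FF$ and $w\in U_{m-1}$. Conjugation by $1+w$ removes the term $[t,w]$. This proves the claim.

By the $\Sigma_5$-symmetry, the claim holds for all the twists. Now pass to the quotient of $U$ given by the symmetric algebra on $\HH_1(M_{0,5};\FF)$, truncated above degree $p$. There conjugation is trivial, and $Z$ factors through $\HH_1(M_{0,5};\ZZ)$. It sends each $t_{ij}$ to a polynomial $E_{ij}(t_{ij})=1+t_{ij}+\cdots$. The classes $t_{12},t_{13},t_{23}$ are linearly independent over $\FF$, so \eqref{eq:lantern} gives
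$$E_{45}(u+v+w)=E_{12}(u)\,E_{13}(v)\,E_{23}(w)$$
in $\FF[u,v,w]$, modulo terms of degree above $p$. Setting variables to zero shows that the four polynomials agree with a single one, say $E=\sum_j e_ju^j$, and that $E(u+v)=E(u)E(v)$ through degree $p$. Comparing coefficients of $u^{j-1}v$ gives $je_j=e_{j-1}$ for $1\leq j\leq p$. Hence $p!\,e_p=1$, which is impossible in $\FF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
For $k\leq 3$ the space $F(\RR^2,k)$ is homotopy equivalent to a point, to $S^1$, or to $S^1\times(S^1\vee S^1)$. These spaces are formal. For $k\geq4$ it has $M_{0,5}$ as a homotopy retract, so by Lemma \ref{lem:retract} it suffices to show that $M_{0,5}$ is not formal.

Let $C$ be a differential graded algebra and let $\mathfrak{m}$ be a finite dimensional nilpotent associative algebra. The set of gauge classes of Maurer--Cartan elements of $C\tensor\mathfrak{m}$ is natural in $\mathfrak{m}$ and invariant under quasi-isomorphisms of $C$ \cite[Theorem 8.1]{ELO}. When $C$ is the cochain algebra of $M_{0,5}$, it is the set of conjugacy classes of homomorphisms $\Gamma\rightarrow1+\mathfrak{m}$.

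Take $\mathfrak{m}=U_{\geq1}/U_{\geq p+2}$. By the definition of $U$, the canonical element of $\HH^1\tensor\HH_1$ is a Maurer--Cartan element of $\HH^*(M_{0,5};\FF)\tensor\mathfrak{m}$. If $M_{0,5}$ were formal, a zig-zag inducing the identity on cohomology would carry this element to a homomorphism $Z\colon\Gamma\rightarrow1+\mathfrak{m}$. Naturality with respect to $\mathfrak{m}\rightarrow\mathfrak{m}/\mathfrak{m}^2$ would give $Z(g)\equiv1+[g]$. This contradicts Proposition \ref{prop:expansion}.
\end{proof}

\section{Examples} \label{sec:examples}

\begin{example} \emph{Three-space.}
The space $F(\RR^3,k)$ is formal and coformal over $\FF_p$ for $k\leq p+1$, and is neither for $k\geq4p+1$. So for fixed $k$, formality fails at all primes up to $(k-1)/4$ and holds at all primes from $k-1$ on. In particular $F(\RR^3,9)$ is a simply connected Koszul space whose cohomology is torsion free and Koszul over every field, but which is not formal over $\ZZ$.
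\end{example}

\begin{example} \emph{The prime two.}
For $n\geq3$, the space $F(\RR^n,k)$ is not formal over $\FF_2$ when $k\geq2n+3$, while Theorem \ref{thm:range} recovers Salvatore's formal range $k\leq n$. In this case $|\widetilde\Pos|$ is an $n$-sphere, and Proposition \ref{prop:tverberg} is the chain level form of the Borsuk--Ulam theorem for maps $S^n\rightarrow S^{n-1}$.
\end{example}

\begin{example} \emph{Open subsets of Euclidean space.}
Let $O\subseteq\RR^n$ be a non-empty open set. The inclusions of a ball in $O$ and of $O$ in $\RR^n$ make $F(\RR^n,k)$ a homotopy retract of $F(O,k)$. By Lemma \ref{lem:retract}, $F(O,k)$ is not formal in characteristic $p$ in the ranges given by Theorems \ref{thm:main} and \ref{thm:plane}.
\end{example}

\begin{example} \emph{Hyperplane arrangements.}
The complement of a complex hyperplane arrangement has the complement of each of its localizations as a homotopy retract. Thus an arrangement with a localization of type $A_3$ has a complement that is non-formal at every prime, although it is rationally formal. This applies to the graphic arrangement of any graph containing a complete subgraph on four vertices. It also applies to the Coxeter arrangements of types $A_\ell$ for $\ell\geq3$, $B_\ell$ and $D_\ell$ for $\ell\geq4$, and $E_6$, $E_7$, $E_8$ and $H_4$.
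\end{example}

\end{document}
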